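\documentclass[12pt]{amsart}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\para}{\par\medskip\refstepcounter{theorem}\noindent\thetheorem.\ }
\newenvironment{pfclaim}{\par\noindent\emph{Proof of the claim.} }
{\hfill$\Diamond$\par\smallskip}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\A}{\mathbb A}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathscr O}
\newcommand{\cF}{\mathscr F}
\newcommand{\cG}{\mathscr G}
\newcommand{\cL}{\mathscr L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fC}{\mathfrak C}
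\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fU}{\mathfrak U}
\newcommand{\fV}{\mathfrak V}
\newcommand{\fW}{\mathfrak W}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\tube}[1]{{]#1[}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}

\begin{document}
\title[Finite generation for wildly ramified coverings]
{Finite generation for wildly ramified coverings of proper rigid spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\setcounter{section}{-1}

\hfill{\small\it ``Il meglio \`e nemico del bene''}

\hfill{\small Italian proverb}

\section{Introduction (Report from a Building Site)}

\subsection{The commission}
Let $K$ be a complete algebraically closed extension of $\mathbb Q_p$, with residue field $k$, and let $X$ be a connected, smooth and proper rigid analytic space over $K$. If $X$ is algebraic, comparison with complex varieties shows that its \'etale fundamental group $\pi_1(X)$ is finitely presented. (Generators and relations are always meant in the topological sense.) One expects $\pi_1(X)$ to be finitely generated, and perhaps finitely presented, for every such $X$. The problem is recorded in the introduction of \cite{AHLS}, whose authors learned it from B.~Zavyalov.

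Both of the usual methods break down. We cannot cut $X$ down to a curve, because it may contain no proper curve. Nor can we assemble $\pi_1(X)$ from affinoid pieces, because wild ramification makes even the group of the closed disc infinitely generated.

\subsection{What was already standing}
P.~Scholze proved that the groups $H^i(X,\Z/p)$ are finite \cite{Sch}, so the maximal pro-$p$ quotient of $\pi_1(X)$ is finitely generated. P.~Achinger, K.~H\"ubner, M.~Lara and J.~Stix proved that the \emph{tame} fundamental group is finitely generated, even for quasi-compact and quasi-separated spaces \cite{AHLS}. I know of no earlier result that bounds the number of generators for a Galois group which is both wildly ramified and far from being a $p$-group, such as a large product of simple groups of order divisible by $p$.

\subsection{The main building}
We obtain such bounds when $X$ has \emph{projective reduction}, that is, a formal model with projective special fibre. This condition plays the role of the K\"ahler condition in rigid geometry (see \cite{Li}, \cite{HL}). It holds for every formal lifting of a projective variety, algebraizable or not.

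For $0<r\leq1$, call a finite \'etale covering of $X$ \emph{$r$-split} if its pullback to any closed unit disc mapping to $X$ is trivial on the open disc of radius $r$. These coverings are classified by a quotient $\pi_1^r(X)$ of $\pi_1(X)$. Tame coverings are $1$-split, and every covering is $r$-split for some $r$, so that
$$
\pi_1(X)=\varprojlim_{r\to0}\pi_1^r(X).
$$
Our main result, theorem \ref{th_main}, says that \emph{if $X$ is normal, connected and proper of dimension $d$, with projective reduction, then every $\pi_1^r(X)$ is finitely generated}. More precisely, $C\cdot r^{-d}$ generators suffice, where $C$ depends only on $X$.

Some consequences can be stated without mentioning ramification (corollary \ref{cor_groups}). A quotient of $\pi_1(X)$ is finitely generated as soon as, modulo a normal pro-$p$ subgroup, its Sylow pro-$p$ subgroups have a finite series with elementary abelian factors. In particular, for each $n$, all the continuous representations of $\pi_1(X)$ of rank $n$ over finite local $\Z_p$-algebras factor through a single finitely generated group.

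\subsection{Two finished rooms}
Suppose that $X$ has a smooth proper formal model, with special fibre $X_0$. We show that a covering of $X$ which does not come from $X_0$ produces a non-zero symmetric differential on $X_0$. This leads to a complete answer in two cases (theorem \ref{th_good}).

\emph{If $H^0(X_0,\Sym^m\Omega^1)=0$ for all $m>0$, the specialization map $\pi_1(X)\to\pi_1(X_0)$ is an isomorphism, and $\pi_1(X)$ is finitely presented.} Here $X_0$ need not be projective.

\emph{If $X_0$ is projective and $\Omega^1_{X_0}$ is strongly semistable of degree zero, the kernel of the specialization map is a pro-$p$ group, and $\pi_1(X)$ is finitely generated.} At least for $p$ large with respect to $d$, this applies to all liftings of weakly ordinary varieties with trivial canonical bundle \cite{PZ}.

\subsection{Scaffolding}
An ample line bundle on the special fibre need not lift to the formal model, but a suitable power of it lifts modulo any given power of $p$. So the model contains proper curves \emph{modulo $p^N$}. We lift such a curve in pieces: one large affine piece, and neighbourhoods of the finitely many remaining points. The pieces glue to a projective curve in characteristic zero. Their maps to $X$ do not glue, but they agree modulo $p^N$, and an $r$-split covering cannot tell them apart when $|p|^N<r$. Thus we get a covering of an algebraic curve of bounded genus.

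We must also keep this covering connected. Bertini's theorem on the special fibre does not suffice by itself: the reduction of a wild covering is often inseparable, and the preimage of a general curve can then be non-reduced. We use instead the \emph{generic} curve through a rational point, over a field with imperfect residue field.

\subsection{Where the roof is missing}
The problem is not solved here in general. The bound $C\cdot r^{-d}$ grows as $r\to0$, and finite generation of $\pi_1(X)$ is equivalent to a bound independent of $r$. Outside the two cases of theorem \ref{th_good}, I have not been able to prove one. Moreover, nothing is proved for spaces that have neither projective nor smooth reduction.

\section{Analytic preliminaries}

\subsection{Formal models}
We normalize the absolute value by $|p|=1/p$, and we put
$$
\omega:=|p|^{p/(p-1)}.
$$
The valuation ring of a valued field $L$ is $\cO_L$, and $\fm$ is the maximal ideal of $\cO_K$. A \emph{geometric extension} of $K$ is a complete algebraically closed valued extension of rank one. We write $\D^d(s)$ and $\D^d(s^-)$ for the closed and the open polydisc of radius $s$, and $\D:=\D^1(1)$. All coverings are finite \'etale.

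Formal schemes are quasi-compact, separated and admissible, i.e.\ flat and topologically of finite type. If $\fX$ is one, then $X$ is its generic fibre, $X_0$ its special fibre, and $\fX_c$ its reduction modulo $c$. The formal fibre of a closed point $x\in X_0$ is $\tube{x}\subset X$.

\para\label{facts}
We shall use the following facts.
\begin{itemize}
\item[(F1)] If $A$ is a reduced affinoid $K$-algebra, its ring $A^\circ$ of power-bounded elements is admissible, with reduced special fibre, and it is finite over every admissible model of $A$. A finite map $A\to B$ of such algebras induces a finite map $A^\circ\to B^\circ$ (\cite[\S6.4]{BGR}; see also \cite[\S2.3]{Ram}).
\item[(F2)] Over any complete valued extension of $K$, an admissible algebra $B$ with reduced special fibre equals $B[1/p]^\circ$ (\cite[Prop.1.1]{BLR}). Hence its generic fibre is connected if and only if its special fibre is.
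\item[(F3)] Let $B$ be a flat, finitely presented algebra over $\cO_L/c$, with $0<|c|<1$. If $f_1,\dots,f_n\in B$ form a regular sequence on the special fibre at each of their common zeros, then they do so in $B$, and $B/(f_1,\dots,f_n)$ is flat (\cite[11.3.8]{EGA}). Applying this modulo all powers of $p$, we get the same flatness statement for admissible $\cO_L$-algebras.
\end{itemize}
Let $\fX$ be a formal scheme over $\cO_K$, and $Y\to X$ a finite morphism with $Y$ reduced. By (F1) and (F2), the rings of power-bounded functions on the preimages of the affine opens of $\fX$ glue to a model $\fY$ of $Y$. It is finite over $\fX$, and $Y_0$ is reduced. We call $\fY$ the \emph{normalization} of $\fX$ in $Y$.

\subsection{Extension of sections}

\para\label{setup_sections}
Let $W=\Sp A$ be a reduced affinoid over $K$, let $s\in|K^\times|$, and let $T=\Sp B$ be a covering of $W\times\D^d(s)$ with a section $\sigma$ over $W\times\{0\}$. For $0<r\leq s$, we say that $\sigma$ \emph{extends to radius $r$} if it is the restriction of a section over $W\times\D^d(r^-)$. Such an extension is unique.

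\begin{lemma}\label{lem_taylor}
In the situation of \eqref{setup_sections}, the following are equivalent:
\begin{enumerate}
\item $\sigma$ extends to radius $r$.
\item For every $w\in W(K)$, the fibre of $\sigma$ at $w$ extends to radius $r$.
\item Over every point of the Shilov boundary of $W$ there is a point $w\in W(L)$, with $L$ a geometric extension of $K$, such that the fibre of $\sigma$ at $w$ extends to radius $r$.
\end{enumerate}
These conditions are unaffected by geometric extensions of $K$.
\end{lemma}
\begin{proof}
Let $u=(u_1,\dots,u_d)$ be the coordinates. Since $T$ is \'etale, $\sigma$ lifts uniquely to a map of $A\langle u/s\rangle$-algebras $B\to A[[u]]$, which we write $b\mapsto\sum_\nu b_\nu u^\nu$. Consider the condition
\begin{equation}\tag{$*$}
|b_\nu|_{\sup}\cdot r^{|\nu|}\leq|b|_{\sup}
\qquad\text{for all $b\in B$ and all $\nu$.}
\end{equation}
Clearly (i) implies (ii) and (iii). If the fibre of $\sigma$ at $w$ extends to radius $r$, then $\sum b_\nu(w)u^\nu$ is a function on $\D^d(r^-)$ bounded by $|b|_{\sup}$. Hence $|b_\nu(w)|r^{|\nu|}\leq|b|_{\sup}$. The supremum norm of $A$ can be computed on $W(K)$, and also on the Shilov boundary, so each of (ii) and (iii) implies $(*)$.

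Conversely, assume $(*)$. Since $A$ is reduced, the supremum norm defines its topology. So our series converge on $W\times\D^d(r')$ for all $r'<r$, and they define the required section. Finally, if (i) holds over a geometric extension, we obtain $(*)$ for the elements of $B$, because supremum norms are preserved by base change.
\end{proof}

\begin{lemma}\label{lem_overconv}
In the situation of \eqref{setup_sections}, let $0\leq s'<s$. If $\sigma$ extends to a section over $W\times\D^d(s')$, then it extends to some radius $r>s'$.
\end{lemma}
\begin{proof}
Let $T(r)$ be the Berkovich space of the preimage of $W\times\D^d(r)$. These spaces are compact Hausdorff, and $T(s')=\bigcap_{r>s'}T(r)$. So the image of the section, which is open and closed in $T(s')$, is cut out by an open and closed subset of some $T(r)$ with $r>s'$. This subset is a covering of $W\times\D^d(r)$. It has degree one along $W\times\{0\}$, hence everywhere.
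\end{proof}

\subsection{The splitting radius}

\begin{definition}
Let $X$ be a rigid space over $K$, and $0<r\leq1$. A covering $Y\to X$ is \emph{$r$-split} if, for every geometric extension $L$ of $K$ and every morphism $\phi:\D_L\to X_L$, the covering $\phi^*Y$ is trivial over $\D_L(r^-)$.
\end{definition}

The $r$-split coverings are stable under finite sums and products, subobjects and quotients. If $X$ is connected, they are therefore classified by a quotient $\pi_1^r(X)$ of $\pi_1(X)$.

For a pro-$p$ group $P$, let $\Phi(P)$ be the closure of $P^p[P,P]$. We say that $P$ has \emph{Frattini length $\leq n$} if $\Phi^n(P)=1$. This property passes to closed subgroups, quotients and products.

\begin{lemma}\label{lem_kummer}
Let $P$ be a finite $p$-group of Frattini length $\leq n$. Every $P$-torsor on $\D(s^-)$ is trivial over $\D((\omega^ns)^-)$.
\end{lemma}
\begin{proof}
By induction on $n$ we may assume that $P$ is elementary abelian, and then that $P=\mu_p$. Let $s'<s$ lie in $|K^\times|$. The Picard group of $\D(s')$ is trivial, so over this disc the torsor is given by $z^p=1+h$, with $h(0)=0$ and $|h|_{\sup}<1$. On $\D((\omega s')^-)$ we have $|h|<\omega$, so the binomial series for $(1+h)^{1/p}$ converges there. As $s'\to s$, the sections through a fixed point over the origin glue.
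\end{proof}

\para
Let $Y\to\D$ be a $G$-torsor, $\xi$ the Gauss point of $\D$, and $F$ its completed residue field. The completed residue field of a point of $Y$ over $\xi$ is a Galois extension $F'$ of $F$. We denote by $I\subset G$ its inertia group. The value group of $F$ is divisible, so $I$ has no tame quotient, i.e.\ it is a $p$-group.

\begin{proposition}\label{prop_radius}
If $I$ has Frattini length $\leq n$, then $Y$ is trivial over $\D((\omega^n)^-)$.
\end{proposition}
\begin{proof}
Let $t$ be the coordinate on $\D$, let $L$ be a geometric extension of $K$ containing $F$, and let $t_L\in L$ be the image of $t$. The substitution $t\mapsto t_L+u$ sends polynomials of Gauss norm one to units of $\cO_L[[u]]$. It therefore extends to a local homomorphism $\cO_F\to\cO_L[[u]]$. The target is strictly henselian, so this map extends to the valuation ring of the unramified extension $(F')^I$.

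Consequently, over the open unit disc centred at $t_L$, the torsor $Y_L$ is induced from an $I$-torsor. By lemma \ref{lem_kummer}, it is trivial over the open disc of radius $\omega^n$ centred at $t_L$.

Now let $T$ be the pullback of $Y$ under the map $Y\times\D\to\D$, $(y,u)\mapsto t(y)+u$, with its diagonal section over $Y\times\{0\}$. The Shilov boundary of $Y$ is the fibre over $\xi$, so condition (iii) of lemma \ref{lem_taylor} holds with $r=\omega^n$. Condition (ii), applied at a point over the origin, gives the assertion.
\end{proof}

\begin{corollary}\label{cor_radius}
Let $X$ be a rigid space over $K$.
\begin{enumerate}
\item If the Sylow $p$-subgroups of $G$ have Frattini length $\leq n$, every $G$-torsor on $X$ is $\omega^n$-split.
\item If $Y\to X$ is $r$-split and $Y'\to Y$ is a torsor under an elementary abelian $p$-group, then $Y'\to X$ is $\omega r$-split.
\item Tame coverings are $1$-split. So are the generic fibres of the \'etale coverings of a formal model of $X$.
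\end{enumerate}
\end{corollary}
\begin{proof}
Assertion (i) follows from proposition \ref{prop_radius}, and (ii) from lemma \ref{lem_kummer}. In (iii) we may pass to a Galois closure. Its pullback to a disc has $I=1$, and we apply the proposition with $n=0$.
\end{proof}

\begin{remark}
That a covering of a disc splits over a smaller disc, of a radius depending only on the degree, is due to Dwork and Robba \cite{DR}. The analogue for annuli is the core of the $p$-adic Riemann existence theorem; see L\"utkebohmert \cite{Lut} and Ramero \cite[\S2.4]{Ram}, where the estimate of lemma \ref{lem_kummer} is also used. The passage from the generic disc to all discs is Dwork's transfer principle. We have given the proof because we need a radius which stays bounded below on classes of groups of unbounded order.
\end{remark}

\begin{lemma}\label{lem_congruent}
Let $\fU$ be a formal scheme with an \'etale map $t:\fU\to\widehat\A^d$, and let $Y\to U$ be an $r$-split $G$-torsor. Let $\fW$ be a smooth affine formal scheme, and $f,g:\fW\to\fU$ two morphisms that agree modulo $c$, where $|c|<r$. Then the $G$-torsors $f^*Y$ and $g^*Y$ are isomorphic.
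\end{lemma}
\begin{proof}
Choose $b\in K$ with $|c|<|b|<r$. The morphism
$$
\fW\times\widehat\A^1\to\widehat\A^d,\qquad
(w,u)\mapsto t(f(w))+u\cdot\frac{t(g(w))-t(f(w))}{b}
$$
agrees with $t\circ f$ modulo $c/b\in\fm$. Since $t$ is \'etale, it lifts uniquely to a morphism $h:\fW\times\widehat\A^1\to\fU$ that agrees with $f$ modulo $c/b$. By the same uniqueness, $h(\cdot,0)=f$ and $h(\cdot,b)=g$.

Put $W':=f^*Y$. The pullback of $h^*Y$ to $W'\times\D$ has a tautological section over $W'\times\{0\}$. Since $Y$ is $r$-split, this section satisfies condition (ii) of lemma \ref{lem_taylor}, so it extends to radius $r$. Its value at $u=b$ is a $W$-morphism $f^*Y\to g^*Y$. This morphism is $G$-equivariant, by the uniqueness of the extension.
\end{proof}

\section{Study of the approximate curves}

\subsection{The special fibre}

\begin{lemma}\label{lem_codim}
Let $\fY$ be a formal scheme over $\cO_K$ with reduced special fibre. Suppose that $Y$ is normal and connected, of dimension $d\geq1$. Then $Y_0$ has pure dimension $d$, and any two of its irreducible components are joined by a chain of components in which consecutive ones meet in dimension $d-1$.
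\end{lemma}
\begin{proof}
Let $\Spf B\subset\fY$ be a connected affine open. By (F2), $B[1/p]$ is a normal domain. Choose a finite injection $R:=K\langle t_1,\dots,t_d\rangle\to B[1/p]$. By (F1), $B$ is finite over the normal domain $R^\circ$. The going-down theorem shows that every component of $\Spec B/\fm B$ dominates $\A^d_k$. This proves the first assertion.

Since $Y_0$ is connected, it remains to show that $\Spec B/\fm B$ stays connected when we remove a closed subset $\Sigma$ of dimension $\leq d-2$. Choose $g_1,g_2\in R^\circ$ whose reductions are non-zero, coprime, and vanish on the image of $\Sigma$. Let $\fV\subset\widehat\A^d$ be the union of the loci where $g_1$ or $g_2$ is invertible. By (F3), the pair $g_1,g_2$ is a regular sequence along its zero locus modulo every power of $p$. Hence $\Gamma(\fV,\cO)=R^\circ$ and $\Gamma(V,\cO)=R$.

The $R$-module $B[1/p]$ is reflexive, so it is the kernel of a map of finite free modules. It follows that the ring of functions on the preimage of $V$ in $\Sp B[1/p]$ is again $B[1/p]$. This ring has no non-trivial idempotents. So the preimage of $V_0$ in $\Spec B/\fm B$ is connected. As it is dense and disjoint from $\Sigma$, we are done.
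\end{proof}

\para\label{setup_proj}
For the rest of this section, $X$ is a normal, connected and proper rigid space of dimension $d\geq2$, and $\fX$ is a model with projective special fibre. After normalizing $\fX$ in $X$, we may assume that $X_0$ is reduced. Fix a very ample line bundle $H$ on $X_0$ whose positive powers have no higher cohomology. The next lemma is a classical observation.

\begin{lemma}\label{lem_bundle}
There is a constant $a$ with the following property. For every non-zero $c\in\fm$ there is an integer $m$, with $2\leq m\leq a/|c|$, such that $H^m$ lifts to a line bundle $\cL$ on $\fX_c$. Moreover, $H^0(\fX_c,\cL)$ is a free $\cO_K/c$-module whose reduction is $H^0(X_0,H^m)$.
\end{lemma}
\begin{proof}
Since $k=\varinjlim_{b\in\fm}\cO_K/b$, the bundle $H$ lifts to $\fX_b$ for some non-zero $b\in\fm$. Given a line bundle on $\fX_b$, lift its transition functions on an affine covering to $\fX$. They satisfy the cocycle condition modulo $b$. Their $p$-th powers satisfy it modulo $b'$, where $|b'|=\max(|pb|,|b|^p)$.

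After a number $j$ of such steps, independent of $c$, we have $|b|^{p-1}\leq|p|$. From then on, each step multiplies $|b|$ by $|p|$. So we may take $m=p^{j+i}$, where $i\geq1$ is the least integer with $p^{-i}\leq|c|$, and $a=p^{j+1}$. The last assertion is cohomology and base change.
\end{proof}

\subsection{The generic curve through a point}

\para\label{setup_curve}
Fix $c$, $m$ and $\cL$ as in lemma \ref{lem_bundle}. Let $Y\to X$ be a connected $G$-torsor, and $\fY$ the normalization of $\fX$ in $Y$. Choose a closed smooth point $x_0\in X_0$ such that $Y_0$ is smooth at all the points above $x_0$, and lift it to $x\in\fX(\cO_K)$.

The sections of $\cL$ that vanish along $x$ form a free direct summand of $H^0(\fX_c,\cL)$. Let $\sigma_1,\dots,\sigma_M$ be a basis. Their reductions span the sections of $H^m$ vanishing at $x_0$. Since $H$ and $H^{m-1}$ are very ample, these reductions generate $H^m$ on $X_0\setminus\{x_0\}$, and they define there an unramified morphism to projective space.

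Let $K'$ be the completion of $K(a_{ij})$ for the Gauss norm, where the $a_{ij}$ are indeterminates, for $1\leq i\leq d-1$ and $1\leq j\leq M$. Its residue field is $k'=k(a_{ij})$. Put
$$
s_i:=\sum_{j=1}^Ma_{ij}\sigma_j\qquad(i=1,\dots,d-1).
$$
Let $\Gamma_c\subset\fX_c\otimes\cO_{K'}$ be the zero scheme of $s_1,\dots,s_{d-1}$. Let $\Gamma_0\subset X_{0,k'}$ be its special fibre, and $\Delta_0\subset Y_{0,k'}$ the scheme-theoretic preimage of $\Gamma_0$.

\begin{lemma}\label{lem_generic}
With the notation of \eqref{setup_curve}:
\begin{enumerate}
\item The $s_i$ form a regular sequence on $X_{0,k'}$ along $\Gamma_0$, and on $Y_{0,k'}$ along $\Delta_0$. Both $\Gamma_0$ and $\Delta_0$ are reduced, of pure dimension one.
\item Outside a finite set of closed points, $\Gamma_0$ is smooth over $k'$ and lies in the smooth locus of $X_{0,k'}$. In particular, $\Gamma_0$ is geometrically reduced.
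\item $\Gamma_0$ and $\Delta_0$ are geometrically connected.
\item $1-\chi(\cO_{\Gamma_0})\leq a'm^d$, for a constant $a'$ depending only on $(X_0,H)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i): Let $S$ be either $X_0$ or $Y_0$, and let $S^*$ be the complement of the fibre over $x_0$. For $i\leq d-1$, the equations $s_1=\dots=s_i=0$ define in $S^*\times\A^{M(d-1)}$ a vector bundle over $S^*$, of corank $i$. This is a reduced scheme. So its generic fibre over $\A^{M(d-1)}$ is reduced, of pure dimension $d-i$. That fibre is the zero scheme of $s_1,\dots,s_i$ in $S^*_{k'}$. For $i<d-1$, the next equation $s_{i+1}$ lowers the dimension of each of its components, so it is not a zero divisor. This proves (i) away from $x_0$.

At a point above $x_0$, the scheme $S$ is smooth of dimension $d$, and our $d-1$ equations define a subscheme of dimension one. So they form a regular sequence, and their zero scheme is Cohen--Macaulay. Being generically reduced, it is reduced.

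(ii): The same dimension count shows that $\Gamma_0$ meets the singular locus of $X_0$ in a finite set. On the smooth locus of $X_0\setminus\{x_0\}$ we apply Bertini's theorem for unramified morphisms \cite[Th.6.3]{Jou}.

(iii): The scheme $\Delta_0$ is the preimage of a linear subspace of codimension at most $d-1$, under the finite morphism from $Y_{0,k'}$ to projective space given by $H^m$. By the connectedness theorem \cite[Th.7.1]{Jou}, its intersection with each irreducible component of $Y_0$ is geometrically connected. It also meets every closed subset of dimension $d-1$. So $\Delta_0$ is geometrically connected by lemma \ref{lem_codim}, and so is its image $\Gamma_0$.

(iv): By (i), the Koszul complex gives
$$
\chi(\cO_{\Gamma_0})=\sum_{i=0}^{d-1}(-1)^i\binom{d-1}{i}\chi(X_0,H^{-im}),
$$
which is a fixed polynomial in $m$, of degree at most $d$.
\end{proof}

Notice that $\Delta_0$ need not be \emph{geometrically} reduced. For this reason we work over $K'$, and not over its algebraic closure, in the next proof.

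\begin{proposition}\label{prop_affine}
There are a dense affine open $Z_0\subset\Gamma_0$, a formal scheme $\fZ$ over $\cO_{K'}$ lifting $\Gamma_c|_{Z_0}$, and a morphism $f:\fZ\to\fX\otimes\cO_{K'}$ lifting the inclusion, such that:
\begin{enumerate}
\item $\Gamma_0$ and $X_{0,k'}$ are smooth at every point of $\Gamma_0\setminus Z_0$;
\item $f^*Y$ is geometrically connected.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Sigma$ be the finite set consisting of $x_0$, the generic points of $\Gamma_0$, the exceptional points of lemma \ref{lem_generic}(ii), and the images of the points where two irreducible components of $\Delta_0$ meet. Since $X_0$ is projective, there is an affine open $U_0\subset X_{0,k'}$ containing $\Sigma$ on which $H^m$ is trivial. Put $Z_0:=U_0\cap\Gamma_0$. Then (i) holds.

Let $\Spf A$ and $\Spf B$ be the opens of $\fX\otimes\cO_{K'}$ and $\fY\otimes\cO_{K'}$ lying over $U_0$. Trivialize $\cL$ on $U_0$, and lift $s_i$ to $f_i\in A$. We have $f_i(x)\in c\cO_{K'}$, so after subtracting constants we may assume that $f_i(x)=0$. By lemma \ref{lem_generic}(i) and (F3), the algebras
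$$
A':=A/(f_1,\dots,f_{d-1})\qquad\text{and}\qquad B':=B/(f_1,\dots,f_{d-1})
$$
are admissible. We take $\fZ:=\Spf A'$, so that $f^*Y=\Sp B'[1/p]$.

The special fibre of $B'$ is obtained from $\Delta_0$ by removing finitely many closed points, each lying on only one irreducible component. It is therefore reduced and connected. By (F2), $f^*Y$ is connected. Finally, $x$ is a point of $Z$ that comes from $X(K)$, and $K$ is algebraically closed, so $f^*Y$ has a $K'$-rational point. A connected affinoid with a rational point is geometrically connected \cite[\S3.2]{Con}.
\end{proof}

\subsection{Closing up the curve}

\begin{theorem}\label{th_main}
Let $X$ be a normal, connected and proper rigid space over $K$, of dimension $d$, with projective reduction. There is a constant $C$ such that, for every $r\in(0,1]$, the group $\pi_1^r(X)$ is generated by at most $C\cdot r^{-d}$ elements.
\end{theorem}
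\begin{proof}
If $d\leq1$, then $X$ is algebraic and the result is known. So we place ourselves in the situation of \eqref{setup_proj}. It suffices to bound the number of generators of the group $G$ of any connected $r$-split torsor $Y\to X$.

Choose $c\in K$ with $r/p\leq|c|<r$, and apply lemma \ref{lem_bundle} and proposition \ref{prop_affine}. Then extend all scalars to a geometric extension $L$ containing $K'$, keeping the same notation. Now $\Gamma_0$ is a reduced connected projective curve over an algebraically closed field, $\Gamma_c$ is flat over $\cO_L/c$ by (F3), and $f^*Y$ is connected.

\begin{claim}\label{cl_glue}
There are a formal scheme $\fC$ over $\cO_L$ with $\fC_c=\Gamma_c$, containing $\fZ$ as an open subscheme, and a $G$-torsor $T$ on its generic fibre such that $T|_Z\simeq f^*Y$.
\end{claim}
\begin{pfclaim}
For each $z\in\Gamma_0\setminus Z_0$, choose a smooth affine neighbourhood $N_z\subset\Gamma_0$ of $z$ with $N_z\setminus\{z\}\subset Z_0$. We may assume that $N_z$ lies in an open subset of $\fX$ which is \'etale over $\widehat\A^d$. The scheme $\Gamma_c|_{N_z}$ is smooth and affine over $\cO_L/c$, so it lifts to a smooth affine formal scheme $\fV_z$. By smoothness, the inclusion $\Gamma_c|_{N_z}\to\fX_c$ lifts to a morphism $g_z:\fV_z\to\fX$.

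Put $\fW_z:=\fV_z\setminus\{z\}$. This formal scheme and the open part of $\fZ$ over $N_z\setminus\{z\}$ are two smooth liftings of the same affine $\cO_L/c$-scheme. Choose an isomorphism between them which is the identity modulo $c$, and use it to glue $\fV_z$ to $\fZ$. Each step adds one point, so no cocycle condition arises. The result is $\fC$.

On $\fW_z$ the morphisms $f$ and $g_z$ agree modulo $c$. By lemma \ref{lem_congruent}, the torsors $f^*Y$ and $g_z^*Y$ are isomorphic over $W_z$. We glue them to obtain $T$.
\end{pfclaim}

Choose a smooth closed point on each irreducible component of $\Gamma_0$, and lift these points to $\fC(\cO_L)$. We get a relative Cartier divisor which is ample on the special fibre. By the algebraization theorem \cite[\S2.13]{Abb}, $\fC$ is the completion of a flat projective curve over $\cO_L$. Its generic fibre $\Gamma$ is a reduced connected projective curve, of arithmetic genus
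$$
p_a=1-\chi(\cO_{\Gamma_0})\leq a'm^d\leq a'(ap)^d\,r^{-d}.
$$
By GAGA, $T$ is an algebraic covering of $\Gamma$. Every connected component of $T$ surjects onto $\Gamma$, so it meets the connected space $T|_Z$. Therefore $T$ is connected, and $G$ is a quotient of $\pi_1(\Gamma)$.

Let $g_1,\dots,g_n$ be the genera of the components of the normalization of $\Gamma$. Let $\beta$ be the first Betti number of the graph that joins these components to the singular points, with one edge for each branch. Since $L$ has characteristic zero, Riemann's existence theorem shows that $\pi_1(\Gamma)$ is generated by $2\sum g_i+\beta$ elements. As $\sum g_i+\beta\leq p_a$, the group $G$ is generated by $2p_a$ elements.
\end{proof}

\begin{corollary}\label{cor_groups}
Let $X$ be as in theorem \ref{th_main}. A quotient $Q$ of $\pi_1(X)$ is finitely generated in each of the following cases.
\begin{enumerate}
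\item $Q$ has a closed normal pro-$p$ subgroup $P$ such that $\pi_1(X)\to Q/P$ factors through some $\pi_1^r(X)$.
\item $Q$ has a closed normal pro-$p$ subgroup $P$ such that the Sylow pro-$p$ subgroups of $Q/P$ have finite Frattini length.
\item For some fixed $n$, $Q$ is the quotient by the intersection of the kernels of all continuous maps $\pi_1(X)\to\GL_n(R)$, where $R$ ranges over the finite commutative local $\Z_p$-algebras.
\end{enumerate}
\end{corollary}
\begin{proof}
(i): By corollary \ref{cor_radius}(ii), $Q/\Phi(P)$ is a quotient of $\pi_1^{\omega r}(X)$, so it is finitely generated. Since $P$ is normal, $\Phi(P)$ lies in the Frattini subgroup of $Q$. Hence generators of $Q/\Phi(P)$ lift to generators of $Q$.

(ii) follows from (i) and corollary \ref{cor_radius}(i).

(iii): Let $P$ be the kernel of the map from $Q$ to the product of the groups $\GL_n(R/\fm_R)$. It is a pro-$p$ group. A Sylow pro-$p$ subgroup of $Q/P$ embeds in a product of unitriangular groups of size $n$ over finite fields of characteristic $p$. So it has Frattini length $\leq n$, and (ii) applies.
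\end{proof}

\begin{remark}
Reduction to a curve by Bertini's theorem is Grothendieck's method for proper schemes \cite[Exp.X]{SGA1}. Esnault and Kindler used it for tame coverings \cite{EK}, and through their work it enters \cite{AHLS}. In those arguments the curve maps to the space under study, or to its special fibre. Our curve $\Gamma$ comes with no map to $X$.
\end{remark}

\section{Coverings of a space with good reduction}

In this section $\fX$ is a connected, smooth and proper formal scheme over $\cO_K$, of relative dimension $d\geq1$, and $\Omega:=\Omega^1_{X_0/k}$. The \'etale coverings of $X_0$ lift uniquely to $\fX$, and this defines the specialization map $\pi_1(X)\to\pi_1(X_0)$. It is surjective, by (F2).

\subsection{The critical radius}

\begin{lemma}\label{lem_etale}
Let $\fT$ be a formal scheme over $\cO_K$ with reduced special fibre and smooth equidimensional generic fibre. Let $Q\to T$ be a $G$-torsor, and $\fQ$ the normalization of $\fT$ in $Q$. The points $z\in T_0(k)$ such that $Q$ is trivial over $\tube{z}$ are the closed points of an open subset. Over this subset, $\fQ\to\fT$ is an \'etale $G$-torsor.
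\end{lemma}
\begin{proof}
The formal fibres of a reduced equidimensional affinoid over $K$, relative to its canonical reduction, are connected \cite[Satz 6.1]{Bos}. So the points of $Q_0$ above $z$ correspond to the connected components of the preimage of $\tube{z}$, and $G$ permutes them transitively. Thus $Q$ is trivial over $\tube{z}$ if and only if these points have trivial stabilizers.

The fixed loci of the elements $g\neq1$ are closed in $Q_0$, and so are their images in $T_0$. Let $\Spf A$ be an affine open avoiding these images, with preimage $\Spf B$. We have $B^G=A$ by (F2), and every maximal ideal of $B$ contains $\fm$, so it has trivial stabilizer. Hence $A\to B$ is Galois and \'etale \cite[Th.1.3]{CHR}.
\end{proof}

\para\label{setup_rho}
Let $\pi:Y\to X$ be a connected $G$-torsor, and $\fY$ the normalization of $\fX$ in $Y$. A \emph{chart} is a non-empty affine open $\fU\subset\fX$ with an \'etale map to $\widehat\A^d$. Small translations lift uniquely through this map, giving a morphism
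$$
U\times\D^d(1^-)\to U,\qquad(x,u)\mapsto x+u,
$$
such that $(x+u)+u'=x+(u+u')$. For fixed $x$, it identifies $\D^d(1^-)$ with the formal fibre containing $x$. For $|c|<1$, the image of $\D^d(|c|)$ consists of the points congruent to $x$ modulo $c$, so it does not depend on the chart.

Let $Y_U:=\pi^{-1}(U)$. Let $\rho$ be the largest number in $(0,1]$ for which there is a morphism
$$
\mu:Y_U\times\D^d(\rho^-)\to Y_U\qquad\text{with}\qquad
\mu(y,0)=y,\quad\pi(\mu(y,u))=\pi(y)+u.
$$
It exists by lemma \ref{lem_overconv}, applied with $s'=0$. The Shilov boundary of $Y_U$ consists of the points that reduce to generic points of $Y_0$, so it is the same for all charts. By lemma \ref{lem_taylor}, $\rho$ is therefore independent of the chart, and it is unchanged by geometric extensions of $K$.

If $\rho=1$, lemma \ref{lem_etale} shows that $\fY\to\fX$ is \'etale.

\para\label{setup_tangent}
Suppose that $\rho<1$, and that $\rho=|c|$ for some $c\in K$. Let $\fT\to\fY$ be the formal scheme that classifies the pairs $(y,x')$ of points of $\fY$ and $\fX$, with values in admissible $\cO_K$-algebras, such that $\pi(y)\equiv x'$ modulo $c$. Over a chart it is $\fY_U\times\widehat\A^d$, and the second projection $q:\fT\to\fX$ is
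$$
q(y,v)=\pi(y)+cv.
$$
Under a change of chart, $v$ is transformed modulo $c$ by the Jacobian matrix. So the special fibre of $\fT$ is the pullback $V\to Y_0$ of the tangent bundle of $X_0$.

Put $Q:=q^*Y$. Its points are the triples $(y,v,y')$ with $\pi(y')=\pi(y)+cv$, and it is a $G$-torsor over $T$ through the action on $y'$. Let $\fQ$ be the normalization of $\fT$ in $Q$.

\begin{proposition}\label{prop_tangent}
In the situation of \eqref{setup_tangent}, $\fQ\to\fT$ is an \'etale $G$-torsor.
\end{proposition}
\begin{proof}
Fix $y\in Y_0(k)$, and a chart containing its image $x$. Let $\Lambda\subset k^d$ be the set of those $v$ for which $Q$ is trivial over the formal fibre of $(y,v)$. By lemma \ref{lem_etale}, $\Lambda$ is Zariski open, and we have to show that $\Lambda=k^d$.

\begin{claim}\label{cl_lift}
Let $\tilde v\in\cO_K^d$ lift $v$. Then $v\in\Lambda$ if and only if there is a morphism $\lambda:\tube{y}\to\tube{y}$ such that $\pi\circ\lambda=\pi+c\tilde v$.
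\end{claim}
\begin{pfclaim}
The formal fibre of $(y,v)$ is $\tube{y}\times(\tilde v+\D^d(1^-))$. Given $\lambda$, the map $(z,\tilde v+w)\mapsto\mu(\lambda(z),cw)$ is a section of $Q$ over it.

Conversely, a section restricts on $\tube{y}\times\{\tilde v\}$ to a morphism $\tube{y}\to Y$ that lifts $\pi+c\tilde v$. Since $\tube{y}$ is connected, the image lies in the formal fibre of a single point above $x$. After composing with an element of $G$, we may assume that this point is $y$.
\end{pfclaim}

Composing the morphisms of claim \ref{cl_lift}, we see that $\Lambda$ is stable under addition. It contains $0$, so it is open and dense. For any $v\in k^d$, the sets $\Lambda$ and $v-\Lambda$ therefore meet, and so $v\in\Lambda$.
\end{proof}

\para\label{setup_A}
We have obtained an \'etale $G$-torsor $Q_0\to V$. The diagonal $y\mapsto(y,0,y)$ gives a section $e$ of it along the zero section of $V$. For $y\in Y_0(k)$, let $A_y\subset G$ be the stabilizer of the connected component of $Q_0|_{V_y}$ that contains $e(y)$. Letting $g\in G$ act on both $y$ and $y'$, we see that
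$$
A_{gy}=gA_yg^{-1}.
$$
Let $S$ be an irreducible component of $Y_0$, with normalization $\tilde S$. Let $Q_S$ be the connected component of $Q_0\times_{Y_0}\tilde S$ that contains the section $e$, and let $A_S\subset G$ be its stabilizer.

\begin{lemma}\label{lem_A}
With the notation of \eqref{setup_A}:
\begin{enumerate}
\item $A_y\subset A_S$ for all $y\in S(k)$, with equality on a dense open subset of $S$.
\item Every $A_S$ is a $p$-group.
\item Some $A_S$ is non-trivial.
\end{enumerate}
\end{lemma}
\begin{proof}
(i): The inclusion is clear. The scheme $Q_S$ is normal and connected, so its generic fibre over $\tilde S$ is connected. This fibre has a rational point, so it is geometrically connected. The same then holds for the fibres over a dense open subset \cite[9.7.7]{EGA}.

(ii): The projection $(y,v,y')\mapsto y'$ extends to a $G$-equivariant morphism $\fQ\to\fY$. It sends $Q_0|_{V_y}$ into a finite fibre of $Y_0\to X_0$, and $e(y)$ to $y$. So it sends the whole component of $e(y)$ to $y$, and $A_y$ fixes $y$. By (i), $A_S$ acts trivially on $S$.

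Let $\eta$ be the Berkovich point of $Y$ that reduces to the generic point of $S$. Its completed residue field has residue field $k(S)$ and value group $|K^\times|$ (\cite[Prop.2.4.4]{Ber}). So $A_S$ lies in the inertia group of $\eta$. That group is a $p$-group, since $|K^\times|$ is divisible.

(iii): Suppose that all the $A_S$ are trivial. Choose a chart over which $Y_0$ is smooth. Over this chart, $e$ extends to a section of $Q_0\to V$. By proposition \ref{prop_tangent}, it lifts to a section of $\fQ$ over $\fY_U\times\widehat\A^d$, which extends the diagonal. This means that $\mu$ extends to $Y_U\times\D^d(\rho)$. By lemma \ref{lem_overconv} it extends to a larger radius, contrary to the definition of $\rho$.
\end{proof}

\subsection{Symmetric differentials and specialization}

\begin{lemma}\label{lem_AS}
Let $S$ be a $k$-variety, $\cF$ a vector bundle on $S$, and $E:=\Spec\Sym\cF$. Every $\Z/p$-torsor on $E$ which is trivial along the zero section has an equation $z^p-z=\alpha$, where $\alpha\in\bigoplus_{m>0}H^0(S,\Sym^m\cF)$.
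\end{lemma}
\begin{proof}
The image of the torsor in $H^1(E,\cO)$ lies in $\bigoplus_{m>0}H^1(S,\Sym^m\cF)$, and it is fixed by Frobenius. Frobenius multiplies the degree $m$ by $p$, so this image vanishes. Hence the torsor has an equation $z^p-z=\alpha$ with $\alpha\in H^0(E,\cO)$. The part of $\alpha$ of degree zero defines a trivial torsor on $S$, so we may drop it.
\end{proof}

\para\label{norms}
Let $f:S\to X_0$ be a finite surjection of degree $N$ from a normal variety, and let $\cG$ be a vector bundle on $X_0$. A non-zero section of $f^*\Sym^m\cG$ is a homogeneous function on $\Spec\Sym f^*\cG$. Its norm to the normal variety $\Spec\Sym\cG$ is a non-zero section of $\Sym^{mN}\cG$. If the first section vanishes at a point $y\in S$, its norm vanishes at $f(y)$.

\begin{theorem}\label{th_good}
Let $\fX$ be a connected, smooth and proper formal scheme over $\cO_K$.
\begin{enumerate}
\item Suppose that $H^0(X_0,\Sym^m\Omega)=0$ for all $m>0$. Then $\pi_1(X)\to\pi_1(X_0)$ is an isomorphism, and $\pi_1(X)$ is finitely presented.
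\item Suppose that $X_0$ is projective, and that $\Omega$ is strongly semistable of degree zero for some polarization. Then the kernel of $\pi_1(X)\to\pi_1(X_0)$ is a pro-$p$ group, and $\pi_1(X)$ is finitely generated.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $Y\to X$ be a connected $G$-torsor which does not come from $X_0$, so that $\rho<1$. We shall derive a contradiction in case (i), and find a non-trivial normal $p$-subgroup of $G$ in case (ii). For this we may replace $K$ by a geometric extension, and so assume that we are in the situation of \eqref{setup_tangent}.

(i): By lemma \ref{lem_A}, some $A_S$ has a quotient $\Z/p$. The corresponding quotient of $Q_S$ is a non-trivial $\Z/p$-torsor on $V\times_{Y_0}\tilde S$, trivial along the zero section. Lemma \ref{lem_AS} yields a non-zero section of the pullback of $\Sym^m\Omega$ to $\tilde S$, for some $m>0$. By \eqref{norms}, this contradicts the hypothesis. So the specialization map is an isomorphism. The group $\pi_1(X_0)$ is finitely presented, as is that of any connected proper scheme over $k$ \cite{LSS}.

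(ii): Tensor products of strongly semistable bundles are strongly semistable (\cite{RR}, \cite[\S6]{Lan}). A locally free quotient of degree zero of a semistable bundle of degree zero is semistable. In particular, if $\cG=\Sym^{n-1}\Omega\otimes\Omega$, then every $\Sym^N\cG$ is semistable of degree zero, so none of its non-zero sections vanishes along a divisor. By \eqref{norms}, the same holds for the non-zero sections of the pullback of $\cG$ to any normal variety finite and surjective over $X_0$.

\begin{claim}\label{cl_divisor}
Let $S$ be a component of $Y_0$, and $D\subset S$ an irreducible closed subset of dimension $d-1$. Then $A_y=A_S$ for all $y$ in a dense open subset of $D$.
\end{claim}
\begin{pfclaim}
Since $A_S$ is a $p$-group, it suffices to show that each surjection $\chi:A_S\to\Z/p$ is non-trivial on $A_y$, for general $y\in D$. Write the torsor defined by $\chi$ as
$$
z^p-z=\alpha_1+\dots+\alpha_n
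$$
as in lemma \ref{lem_AS}, with $\alpha_i$ homogeneous of degree $i$ and $\alpha_n\neq0$. Let $d\alpha_n$ be the differential of $\alpha_n$ along the fibres of $V$. It is a section of the pullback of $\Sym^{n-1}\Omega\otimes\Omega$.

Suppose that $d\alpha_n=0$, so that $\alpha_n$ is a polynomial in the $p$-th powers of the fibre coordinates. Replace $\tilde S$ by its normalization in $k(\tilde S)^{1/p}$. This changes neither the \'etale coverings nor the fibres over closed points. Now $\alpha_n=\gamma^p$ for a global homogeneous function $\gamma$, and we may replace $\alpha_n$ by $\gamma$, which lowers $n$. The torsor is non-trivial, so after finitely many such steps we reach an equation with $d\alpha_n\neq0$.

By the foregoing, $d\alpha_n$ does not vanish at a point $\tilde y$ above a general point $y$ of $D$. So the leading form of the polynomial $\sum\alpha_i(\tilde y)$ on $V_y$ is not a $p$-th power. This polynomial is therefore not of the form $h^p-h$, and the torsor is non-trivial on $V_y$, as required.
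\end{pfclaim}

By claim \ref{cl_divisor}, we have $A_S=A_{S'}$ whenever $S$ and $S'$ meet in dimension $d-1$. By lemma \ref{lem_codim}, all the $A_S$ are then equal to a single subgroup $A$. Since $A_{gS}=gA_Sg^{-1}$, this subgroup is normal. By lemma \ref{lem_A}, it is a non-trivial $p$-group.

Now let $G$ be any finite quotient of $\pi_1(X)$, and let $P$ be its largest normal $p$-subgroup. The group $G/P$ has no non-trivial normal $p$-subgroup, so the corresponding covering comes from $X_0$. Thus the kernel of the specialization map has its image in $P$, which shows that this kernel is a pro-$p$ group. By corollary \ref{cor_radius}(iii), $\pi_1(X_0)$ is a quotient of $\pi_1^1(X)$. So $\pi_1(X)$ is finitely generated, by corollary \ref{cor_groups}(i).
\end{proof}

\begin{remark}
Measuring wild ramification by the radius of the tubes over which a covering splits is the idea of Abbes and Saito \cite{AS}. That a differential form appears at the critical radius goes back, for characters, to Kato's refined Swan conductor \cite{Kat}. The construction \eqref{setup_tangent} and the use of the group law in proposition \ref{prop_tangent} are analytic versions of Saito's dilatation of the diagonal \cite{Sai}. Theorem \ref{th_good}(i) may be compared with a theorem of Brunebarbe, Klingler and Totaro \cite{BKT}: on a compact K\"ahler manifold without symmetric differentials, every linear representation of the fundamental group has finite image.
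\end{remark}

\end{document}
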